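# A smoothing criterion for Calabi–Yau threefolds with isolated canonical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedman's criterion decides when a nodal Calabi–Yau threefold is smoothable. We extend it to threefolds with any mixture of unobstructed and toric isolated canonical singularities, without assuming $\mathbb Q$-factoriality. Smoothability is then equivalent both to a relation among local periods and to a topological condition on vanishing cycles. For arbitrary isolated canonical singularities, we prove that the topological condition is sufficient and that the period condition is necessary. We reduce sufficiency of the period condition to a local question. The proof rests on a formula for the dimension of the smoothing components of rational Gorenstein threefold singularities. As an application, we give a combinatorial test that decides smoothability for all Batyrev threefolds with isolated singularities.

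## 1. Introduction

In this paper a *Calabi–Yau threefold* is a normal complex projective threefold $X$ with isolated canonical singularities, $\omega_X\cong\mathcal O_X$ and $H^1(\mathcal O_X)=0$. We fix a generator $\Omega$ of $\omega_X$. A *volume form* on a family is a generator of the relative dualizing sheaf. Homology and cohomology have complex coefficients.

Suppose that every singular germ of $X$ is smoothable. When is $X$ smoothable?

### Previous results

- For nodes, $X$ is smoothable exactly when the exceptional curves of a small resolution satisfy a homology relation with all coefficients nonzero. This is Friedman's criterion [F1], combined with the unobstructedness theorem of Kawamata, Ran and Tian. Namikawa [N2] extended it to terminal singularities.
- For complete intersection points, results of Namikawa–Steenbrink [NS], Gross [Gr], Friedman–Laza [FL] and Tenie [Te] give deformations with only nodes. They give smoothings when $X$ is $\mathbb Q$-factorial.
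- Beyond complete intersections, the general existence theorems assume $\mathbb Q$-factoriality. They treat Gross's "good" germs [Gr], unobstructed or toric germs (Namikawa [N1]), and germs whose smooth fibres are dense in the local deformation space (Imagi [Im]).
- Without $\mathbb Q$-factoriality, Wuebben used vanishing periods to obtain a necessary condition for nodes and cones over del Pezzo surfaces of degrees 6 and 7 [W1]. He then proved an exact criterion for five specific germs [W2]: the node, and the anticanonical cones over $\mathbb P^1\times\mathbb P^1$ and over the del Pezzo surfaces of degrees 5, 6 and 7. That method does not allow other germs, such as the cubic cone, to occur alongside these.

### Results

Let $U$ be the smooth locus of $X$, and let $L=\bigsqcup L_p$ be the union of the links of the singular points. Put
$$K=\ker\big(H_3(L)\to H_3(U)\big).$$
This space is spanned by the cycles cut on $L$ by the Weil divisors of $X$ (§3). In particular it vanishes if $X$ is $\mathbb Q$-factorial.

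Let $B_p$ be the base of the semiuniversal deformation of $(X,p)$. For each $p$, choose a smoothing component $S_p\subset B_p$, with Milnor fibre $M_p$, and put $S=\prod S_p$. Replacing a conical neighbourhood of each $p$ by $M_p$ gives a closed oriented 6-manifold $N$. Any smoothing of $X$ along $S$ has fibre $N$.

Let $q$ be a singular point of the fibre over a point $y\in S_p$ near $0$, where $y=0$ is allowed. An arc in $S_p$ through $y$ whose other fibres are smooth induces a smoothing of $q$. We call this an *adjacent smoothing*. Its Milnor fibre $M_q$ embeds in $M_p\subset N$.

Consider three conditions.

- **(Top)** For every adjacent smoothing sufficiently near the origin, the map $H_3(M_q)\to H_3(N)$ is nonzero.
- **(Sm)** $X$ has a one-parameter smoothing that is induced at each $p$ by an arc in $S_p$.
- **(Per)** The germs $(X,p)$ have one-parameter smoothings induced by arcs in $S_p$, with volume forms $\Omega_{p,t}$ extending $\Omega$, such that
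$$\sum_p\int_{\gamma_p}\Omega_{p,t}=0\qquad\text{for all }(\gamma_p)\in K\text{ and all small }t.$$

The threefold $X$ is smoothable exactly when (Sm) holds for one of the finitely many choices of $S$.

Call a one-parameter smoothing of a singular germ *phantom* if the intersection form on $H_3$ of its Milnor fibre is zero and some volume form on the family is exact on every nearby Milnor fibre.

**Theorem A.** *Let $X$ have arbitrary isolated canonical singularities, and let $S$ be any choice of smoothing components.*

1. *$X$ has arbitrarily small deformations $X'$ along $S$ such that $H_3(M_q)\to H_3(N)$ is zero for every singular point $q$ of $X'$.*
2. *(Top) $\Rightarrow$ (Sm) $\Rightarrow$ (Per).*
3. *If (Per) holds, then $X'$ can be chosen so that each of its singular points has a phantom adjacent smoothing. In particular, (Per) $\Leftrightarrow$ (Sm) if no adjacent smoothing is phantom.*

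Nothing is assumed about the spaces $B_p$. They may be nonreduced and may have components that contain no smoothing.

When $X$ is $\mathbb Q$-factorial, (Top) says only that $b_3(M_q)>0$. Indeed, $H_3(M_q)\to H_3(M_p)$ is injective by [AN], and $H_3(M_p)\to H_3(N)$ is injective when $K=0$.

**Theorem B.** *Suppose that each singular germ of $X$ is either unobstructed ($B_p$ is smooth) or toric. Then (Top), (Sm) and (Per) are equivalent.*

The unobstructed germs include all complete intersections and, by the Buchsbaum–Eisenbud structure theorem, all germs of embedding dimension at most 6. Thus Theorem B covers the terminal case and the anticanonical cones over all smooth del Pezzo surfaces, in any combination. For nodes, (Per) is Friedman's relation, with the periods as its coefficients.

The local input is the following formula, in which $b^{21}$ is a Du Bois invariant (§2).

**Theorem C.** *Let $M$ be the Milnor fibre of a smoothing component of an isolated rational Gorenstein threefold singularity. Write $b_3(M)=2g+r$, where $2g$ is the rank of the intersection form. Then the component has dimension $b^{21}+g+r$.*

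For toric germs the criterion becomes combinatorial. Such a germ is the toric variety of the cone over a lattice polygon $Q$ with primitive edges. A *labelling* of $Q$ consists of a Minkowski decomposition $Q=Q_0+\dots+Q_m$ into primitive segments and unimodular triangles, together with pairwise distinct numbers $\zeta_0,\dots,\zeta_m$. Each edge of $Q$ comes from one summand and inherits its number. For a vertex $v$, let $a_v$ be the jump of these numbers at $v$ as one goes around $Q$.

**Corollary D.** *Suppose that all singular points of $X$ are toric, with polygons $Q_p$. Then $X$ is smoothable if and only if the $Q_p$ have labellings such that*
$$\sum_p\sum_{v}d_{p,v}\,a_{p,v}=0$$
*for every Weil divisor on $X$. Here $\sum_v d_{p,v}D_v$ expresses the local class of the divisor at $p$ in terms of toric divisors.*

**Corollary E.** *Let $\Delta$ be a reflexive 4-polytope with primitive edges. Let $X$ be a general anticanonical hypersurface in the toric variety of its face fan. Then $X$ is smoothable if and only if one can choose, for each singular point, a labelling of the corresponding 2-face so that the jumps sum to zero at every vertex of $\Delta$. In particular:*

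1. *If every singular 2-face admits a labelling and has dual edge of length at least 2, then $X$ is smoothable.*
2. *If $X$ has exactly one singular point, then $X$ is not smoothable.*

Part 1 removes the irreducibility hypothesis from the simultaneous smoothing theorem of [W3], as asked in Question 8.2 there. Part 2 settles the case marked open in Table 1 of that paper.

**What is not proved.** I do not know whether a rational Gorenstein threefold singularity can have a phantom smoothing. If none can, Theorem A gives an exact criterion for all isolated canonical singularities.

**Method.** We show that the deformations of $X$ along $S$ form a space of dimension at least $\frac12 b_3(N)-1$, whether or not a smoothing exists. This is the number of moduli that a smoothing would have. An equisingular family can be this large only if its vanishing cycles are zero in $N$. The use of dimension estimates for obstructed deformations comes from [Gr], the comparison with equisingular families from [NS], and the use of periods from [W1].

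## 2. One singular point

Let $V$ be a small contractible Stein representative of an isolated rational Gorenstein threefold singularity, with smooth locus $V^\circ$ and link $L$. Let $\pi:\widehat V\to V$ be a log resolution that is an isomorphism over $V^\circ$, with reduced exceptional divisor $E$. Put
$$\mathcal A^i=\Omega^i_{\widehat V}(\log E),\qquad \mathcal A^i_c=\mathcal A^i(-E),\qquad b^{ij}=h^j(\mathcal A^i_c)\ \ (j>0),$$
and $\sigma=b_2(L)=b_3(L)$. We use the following standard facts.

- **(H1)** $b^{ij}=0$ if $i+j>3$ [St2]. Also $b^{0j}=0$, since rational singularities are Du Bois [St1].
- **(H2)** The complex $\mathcal A^\bullet$ computes $H^*(V^\circ)$. The complex $\mathcal A_c^\bullet$ computes $H^*(\widehat V,E)=0$.
- **(H3)** $H^j(\mathcal A^i|_E)=\mathrm{Gr}^i_FH^{i+j}(L)$. The groups $H^1(L)$ and $H^4(L)$ vanish, while $H^2(L)$ has type $(1,1)$ and $H^3(L)$ has type $(2,2)$. These statements follow from $H^{>0}(\mathcal O_E)=0$, semipurity and duality [St1].
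- **(H4)** For $j\le2$, the group $H^j_E(\mathcal A^2)$ is dual to $H^{3-j}(\mathcal A^1_c)$ [Ka].
- **(H5)** Since $V$ has depth 3, $T^1_V=H^1(V^\circ,\Theta)$ [Sc]. Contraction with a volume form identifies this with $H^1(V^\circ,\Omega^2)$.

The next lemma is essentially known; compare [NS, N1, FL].

**Lemma 2.1.**

1. *$b^{12}=0$ and $b^{21}\le b^{11}$.*
2. *$\pi_*\mathcal A^2_c$ is the sheaf $\Omega_V^{[2]}$ of reflexive 2-forms.*
3. *$\dim T^1_V=b^{11}+b^{21}+\sigma$.*
4. *Every holomorphic 3-form on $V^\circ$ has class zero in $H^3(L)$. The map $\mathbb H^3(V^\circ,\Omega^{\ge2})\to H^3(L)$ is surjective.*

*Proof.* (1) The spectral sequence with $E_1^{ij}=H^j(\mathcal A^i_c)$ converges to zero. By (H1), no nonzero differential enters or leaves $E^{12}$. The only possible nonzero differential involving $E^{21}$ is $d_1:E_1^{11}\to E_1^{21}$.

(2) By (1) and (H4), $H^1_E(\mathcal A^2)=0$. So 2-forms on $V^\circ$ extend to sections of $\mathcal A^2$. These lie in $\mathcal A_c^2$ because $\mathrm{Gr}_F^2H^2(L)=0$.

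(3) Restriction to $E$ gives $h^1(\mathcal A^2)=b^{21}+\sigma$ and $H^2(\mathcal A^2)=0$. Now apply (H4) to the exact sequence
$$0\to H^1(\mathcal A^2)\to H^1(V^\circ,\Omega^2)\to H^2_E(\mathcal A^2)\to0 .$$

(4) A holomorphic 3-form extends to a section of $\omega_{\widehat V}=\mathcal A^3_c$, so its class comes from $\mathbb H^3(\mathcal A_c^\bullet)=0$. Next, $H^3(\mathcal O_{\widehat V})=0$, and $H^2(\mathcal A^1)=0$ by (1) and (H3). Hence $\mathbb H^3(\mathcal A^{\ge2})\to H^3(L)$ is already surjective. ∎

### Periods

Consider a deformation of $V$ over a germ $(P,0)$, possibly nonreduced, together with a volume form. Near $L$ the family is smooth, and its relative de Rham complex resolves the inverse image of $\mathcal O_P$. The volume form therefore has a class
$$m\in H^3(L)\otimes\mathcal O_{P,0},$$
which is compatible with base change. We call $m$ the *period map*.

**Lemma 2.2.** *We have $m(0)=0$. The differential of $m$ at $0$ is the Kodaira–Spencer map followed by a surjection $\rho:T^1_V\to H^3(L)$, which depends only on the volume form $\Omega$ of the central fibre. If $b^{11}=0$, then $\rho$ is an isomorphism.*

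*Proof.* The first claim follows from Lemma 2.1(4).

Trivialize a first-order deformation on a Stein cover of $V^\circ$. Let $\theta_{ij}$ be the transition vector fields and $\Omega+\varepsilon\Omega_i$ the local volume forms. Up to signs, the pair $(\theta_{ij}\lrcorner\,\Omega,\ \Omega_i)$ is a Čech 3-cocycle of $\Omega^{\ge2}$, and its class in $H^3(L)$ is the derivative of $m$. By (H5), every such cocycle arises in this way.

By Lemma 2.1(4), this class depends only on $[\theta_{ij}]\in T^1_V$ and takes every value in $H^3(L)$. The last claim follows from Lemma 2.1(1) and (3). ∎

### Proof of Theorem C

The Milnor fibre $M$ has the homotopy type of a 3-complex. Hence $H^1(M)$ injects into $H^1(L)=0$, and there is an exact sequence
$$H_3(L)\to H_3(M)\to H_3(M,L)\to H_2(L)\to H_2(M)\to0 .$$
The second map is the intersection form. Thus its radical, of dimension $r$, is the image of $H_3(L)$, and $b_2(M)=\sigma-r$. The Euler number of $M$ is therefore
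$$e(M)=1+\sigma-2g-2r. \tag{1}$$

We follow Wahl's method for surfaces [Wa]. Choose a one-parameter smoothing on the given component, and let $d$ be the dimension of the component. By Looijenga [Lo], the smoothing is the germ of a flat projective family $\mathcal Y$ over a disc, where $Y_0$ has only this singular point and the other fibres $Y_t$ are smooth. By Greuel–Looijenga [GL], $d$ is the length of the cokernel of the injection
$$\Theta_{\mathrm{rel}}|_{Y_0}\to\Theta_{Y_0}.$$
The sheaf $\Theta_{\mathrm{rel}}\otimes\omega_{\mathrm{rel}}$ is flat over the disc, so
$$d=\chi(\Omega^{[2]}_{Y_0})-\chi(\Omega^2_{Y_t})=b^{21}+\chi(\mathcal A_c^2)-\chi(\Omega^2_{Y_t}). \tag{2}$$
Here the logarithmic sheaves are taken on a log resolution of $Y_0$. The second equality uses Lemma 2.1(2) and (H1).

Put $x=\chi(\mathcal O_{Y_0})=\chi(\mathcal O_{Y_t})$, and let $e^\circ$ be the Euler number of the smooth locus of $Y_0$. By (H1), (H3) and Serre duality,
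$$\chi(\mathcal A_c^0)=x-1,\qquad \chi(\mathcal A_c^1)=-\chi(\mathcal A^2)=\sigma-\chi(\mathcal A_c^2),\qquad \chi(\mathcal A_c^3)=-x .$$
Taking alternating sums on the resolution and on $Y_t$ gives
$$e^\circ=2x-1-\sigma+2\chi(\mathcal A_c^2),\qquad e^\circ+e(M)=2x+2\chi(\Omega^2_{Y_t}).$$
Subtracting and using (1), we get $\chi(\mathcal A_c^2)-\chi(\Omega^2_{Y_t})=g+r$. Substituting in (2) proves the theorem. ∎

By Lemma 2.1(3), the codimension of the component in the Zariski tangent space is
$$\dim T^1_V-d=b^{11}-g+\sigma-r. \tag{3}$$

**Proposition 2.3.** *An unobstructed or toric germ has no phantom smoothing.*

*Proof.* Suppose that there is one. We first show that $b^{11}=0$. For a toric germ, $\dim T^1_V$ and $\sigma$ both equal the number of vertices of the polygon minus 3 [Al], so Lemma 2.1(3) gives the claim. For an unobstructed germ, (3) with $g=0$ gives $b^{11}+(\sigma-r)=0$, and both terms are nonnegative.

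Let $B_V$ be the semiuniversal base and $\gamma:(\mathbb C,0)\to B_V$ the classifying arc. Extend the exact volume form from the graph of $\gamma$ to the family over $B_V\times\mathbb C$.

By Lemma 2.2, the zero scheme of the period map has a one-dimensional tangent space. By Lemma 2.1(4), it contains $\{0\}\times\mathbb C$. So it equals this line. But it also contains the graph of $\gamma$. Hence $\gamma$ is constant, a contradiction. ∎

## 3. The Kuranishi space

We return to $X$. The sheaves $\mathcal A^i$ and $\mathcal A^i_c$ now live on a log resolution $\widehat X$. Let $W\subset U$ be the complement of open conical neighbourhoods of the singular points, so that $\partial W=L$. From now on $b^{11}$, $\sigma$, $g$ and $r$ denote sums over the singular points, and $k=\dim K$.

Hodge theory gives
$$H^j(\mathcal A^i)=\mathrm{Gr}_F^iH^{i+j}(U),\qquad H^j(\mathcal A^i_c)=\mathrm{Gr}_F^iH_c^{i+j}(U).$$
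Let $H^j_!$ be the image of $H^j_c(U)\to H^j(U)$. It is pure of weight $j$ and dual to $H_!^{6-j}$. The Hodge numbers of $H^3_!$ are $(1,h,h,1)$ for some $h=h(X)$. Thus the intersection form on $H_3(W)$ has rank $2h+2$.

Serre duality gives $H^2(\mathcal O_X)=0$, so $H^2_c(U)=H^2(X)=\operatorname{Pic}(X)\otimes\mathbb C$. Consequently $H^4_!$ has type $(2,2)$. A class in $H^4_!$ is zero as soon as it integrates to zero on every smooth very ample divisor of $X$ contained in $U$.

By (H3), $H^2(U)$ is pure of weight 2. It is therefore a quotient of $H^2(\widehat X)$, which is spanned by divisors. Poincaré duality identifies $K$ with the image of $H^2(U)\to H^2(L)$. This proves that $K$ is spanned by the cycles cut by Weil divisors.

**Lemma 3.1.** $\dim T^1_X=h+\sigma-k+b^{11}$.

*Proof.* As in (H5), $T^1_X=H^1(U,\Omega^2)$. There is an exact sequence
$$0\to H^1(\mathcal A^2)\to H^1(U,\Omega^2)\to H^2_E(\mathcal A^2)\to H^2(\mathcal A^2).$$
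The image of $H^3(U)\to H^3(L)$ is the annihilator of $K$, and it has type $(2,2)$. Hence $h^1(\mathcal A^2)=h+\sigma-k$. By (H4), it remains to show that the last map is zero.

That map is dual to the restriction
$$H^1(\widehat X,\mathcal A^1_c)\to\bigoplus_pH^1(\widehat V_p,\mathcal A^1_c).$$
By degeneration of the global Hodge spectral sequence, every class on the left lifts to $\mathbb H^2(\widehat X,\mathcal A_c^{\ge1})$. But $\mathbb H^2(\widehat V_p,\mathcal A_c^{\ge1})=0$ by (H1) and (H2). So the restriction is zero. ∎

The principle that obstructions are local is due to Gross [Gr]; see also [F2]. We give a direct proof using closed 3-forms, in the manner of Goto [Go].

**Lemma 3.2.** *Let $A'\to A$ be a surjection of Artin local $\mathbb C$-algebras with kernel $\mathbb C\varepsilon$. If the singular germs of a deformation $X_A$ lift to $A'$, then $X_A$ lifts to $A'$.*

*Proof.* Choose lifts on a Stein cover in which each singular point lies in only one open set. The obstruction to gluing them is a class $o\in H^2(X,\Theta_X)$.

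It suffices to show that $o|_U=0$. In that case $U_A$ lifts. Near $p$ this lift differs from the chosen one by a class in $H^1(V_p^\circ,\Theta)=T^1_{V_p}$, so it extends across $p$.

By Lemma 2.1(2), the restriction of $o\lrcorner\,\Omega$ to $U$ factors through
$$H^2(X,\Omega^{[2]}_X)\to H^2(\mathcal A^2_c)\to H^2(\mathcal A^2).$$
Its image in the last group lies in $H^4_!$. So it is enough to show that $o\lrcorner\,\Omega$ integrates to zero on every smooth compact divisor $D\subset U$.

Since $H^1(\mathcal O_X)=0$, the family $X_A$ has a volume form extending $\Omega$. Represent $U_A$ by a Beltrami form $\varphi$. The volume form then becomes a closed $A$-valued 3-form $f\exp(\varphi\lrcorner)\Omega$ on $U$. Lift $f$ and $\varphi$ arbitrarily to $A'$. The resulting form $\Omega'$ satisfies $d\Omega'=\varepsilon\psi$ for a 4-form $\psi$.

By the Tian–Todorov identity, $\psi$ has type $(3,1)+(2,2)$. Its $(2,2)$-part is the contraction of $\Omega$ with the Maurer–Cartan defect of the lift of $\varphi$, so it represents $\pm\,o\lrcorner\,\Omega$.

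On the other hand, $\psi$ is exact: apply to $d\Omega'=\varepsilon\psi$ a linear functional on $A'$ that takes the value 1 on $\varepsilon$. Hence $\int_D\psi^{2,2}=\int_D\psi=0$. ∎

Let $B$ be the Kuranishi space of $X$. We have $H^0(\Theta_X)=H^0(\mathcal A_c^2)\subset H^0(\Omega^2_{\widehat X})=0$. So the Kuranishi family is universal at every point near $0$, and its Kodaira–Spencer maps are injective. Its fibres are again Calabi–Yau threefolds in our sense, by [El] and the vanishing of $H^1(\mathcal O_X)$ and $H^2(\mathcal O_X)$.

Fix a volume form on this family extending $\Omega$. A *chart* consists of:

- a closed embedding of germs $B\subset P=\prod_pB_p\times\mathbb C^n$ whose components $B\to B_p$ classify the local deformations;
- volume forms on the local families over $P$ that agree over $B$ with the fixed global one.

Charts exist. One can take any embedding of $B$ in $\mathbb C^n$ as the last component, and then extend the volume forms from a closed subspace. A chart has a period map $m:P\to H^3(L)$.

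**Lemma 3.3.** *Put $c=\dim T_0P-\dim T_0B$. Then $B$ is defined in $P$ by the $k$ equations $m|_K=0$ together with $c-k$ further equations.*

*Proof.* Over $B$, the class $m$ comes from $H^3(W)\otimes\mathcal O_{B,0}$. So the $k$ components of $m|_K$ lie in the ideal of $B$. Their differentials are independent by Lemma 2.2. Complete them to $c$ elements of this ideal with independent differentials. These define a germ $B'\supset B$ with $T_0B'=T_0B$.

We show by induction on length that every Artinian point of $B'$ lies in $B$. Let $A'\to A$ be as in Lemma 3.2, and let $u\in B'(A')$ restrict to a point of $B(A)$. The components of $u$ in the $B_p$ lift the germs of the corresponding deformation $X_A$. By Lemma 3.2 and versality, $u|_A$ lifts to some $u'\in B(A')$. The two lifts differ by an element of $T_0B'=T_0B$. Hence $u\in B(A')$. ∎

## 4. The dimension count

Fix a chart, and consider the analytic set
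$$Z=\{\,u\in S\times\mathbb C^n:\ m(u)|_K=0\,\}.$$

**Proposition 4.1.** *Let $Z'$ be any irreducible component of the germ $(Z,0)$. There are points $s\in Z'\cap B$ arbitrarily close to $0$ such that $H_3(M_q)\to H_3(N)$ is zero for every singular point $q$ of $X_s$ and every adjacent smoothing of $q$.*

*Proof.* Put $M=\bigsqcup M_p$. Let $K_0$ be the kernel of $K\to H_3(M)$, and let $k_0=\dim K_0$. Put $\nu=r-k+k_0$.

*Step 1: the topology of $N$.* Let $I$ and $J$ be the images of $H_3(M)$ and $H_3(W)$ in $H_3(N)$. They are orthogonal complements, by Poincaré–Lefschetz duality. Mayer–Vietoris gives
$$\ker\big(H_3(M)\to H_3(N)\big)=\operatorname{im}\big(K\to H_3(M)\big). \tag{4}$$
This space has dimension $k-k_0$, so $\dim I=2g+\nu$.

The intersection form has rank $2g$ on $I$, so $\dim(I\cap J)=\nu$. It has rank $2h+2$ on $J$, so $\dim J=2h+2+\nu$. Adding the dimensions of $I$ and $J$ gives
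$$\tfrac12b_3(N)-1=h+g+\nu. \tag{5}$$

*Step 2: a lower bound.* Periods over $K_0$ vanish on smooth local fibres by Stokes' theorem. By density they vanish on all of $S\times\mathbb C^n$. Thus $Z$ is defined there by $k-k_0$ equations, and
$$\dim Z'\ge\dim S+n-k+k_0 .$$
By Lemma 3.3, $Z'\cap B$ is defined in $Z'$ by $c-k$ equations. Let $\Sigma$ be an irreducible component of $Z'\cap B$ at $0$, and put $\tau=\sum_p\dim T^1_{V_p}$. Then $c=\tau+n-\dim T^1_X$. Lemma 3.1 and formula (3) give
$$
\begin{aligned}
\dim\Sigma&\ge\dim T^1_X-(\tau-\dim S)+k_0\\
&=(h+\sigma-k+b^{11})-(b^{11}-g+\sigma-r)+k_0\\
&=h+g+\nu .
\end{aligned}
$$
By (5), $\dim\Sigma\ge\frac12b_3(N)-1$.

*Step 3: an upper bound.* Over the smooth locus of $\Sigma$, take a log resolution of the total family and of the locus of singular points of its fibres. By generic smoothness, it is a simultaneous log resolution near a general point $s\in\Sigma$. The injective Kodaira–Spencer map
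$$T_s\Sigma\to T^1_{X_s}=H^1(U_s,\Theta)$$
therefore factors through $H^1(\widehat X_s,\Theta(-\log E))$.

The volume form of $X_s$ is holomorphic on $\widehat X_s$, and $\Theta(-\log E)\otimes\omega_{\widehat X_s}=\mathcal A_c^2$. After contraction with the volume form, the Kodaira–Spencer map thus factors through
$$H^1(\widehat X_s,\mathcal A_c^2)\to H^1(\widehat X_s,\mathcal A^2).$$
This map has rank $h(X_s)$. Hence $\dim\Sigma\le h(X_s)$.

*Step 4: conclusion.* Steps 2 and 3 give $2h(X_s)+2\ge b_3(N)$.

Choose adjacent smoothings of the singular points of $X_s$, using one arc for each $p$. They express $N$ as the union of the exterior $W_s$ of $X_s$ and the Milnor fibres $M_q$. The intersection form on $H_3(W_s)$ has rank $2h(X_s)+2$, so $H_3(W_s)\to H_3(N)$ is surjective. The image of $H_3(M_q)$ is orthogonal to the image of $H_3(W_s)$, and is therefore zero. ∎

### Proof of Theorem A

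Part 1 is Proposition 4.1, for any chart and any $Z'$.

For part 2, suppose that (Top) holds. Then the threefolds $X_s$ of the proposition have no singular points. So smooth fibres occur arbitrarily near $0$ in $B\cap(S\times\mathbb C^n)$, and curve selection gives (Sm).

If (Sm) holds, extend $\Omega$ to a volume form on the smoothing. Classes in $K$ bound in $W$, so Stokes' theorem gives (Per).

For part 3, let $\gamma=(\gamma_p)$ be the arcs in (Per). Start with a chart $B\subset P_0$, and put $P=P_0\times\mathbb C$ with $B\subset P_0\times\{0\}$. The curve
$$\Gamma=\{(\gamma(t),0,t)\}\subset P$$
meets $B$ scheme-theoretically in the reduced origin. The local volume forms over $B$ and the forms $\Omega_{p,t}$ over $\Gamma$ agree there. They therefore glue over $B\cup\Gamma$ and extend over $P$. This gives a chart in which $\Gamma\subset Z$.

Apply Proposition 4.1 to a component $Z'$ containing $\Gamma$, and put $X'=X_s$. The general local fibres over $Z'$ are smooth. So there is an arc in $Z'$ through $s$ whose other local fibres are smooth. It induces an adjacent smoothing, with a volume form, of each singular point $q$ of $X'$.

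The map $H_3(M_q)\to H_3(N)$ is zero, so the intersection form on $H_3(M_q)$ is zero. By (4), every 3-cycle in $M_q$ is homologous in $M$ to a class from $K$. Its period vanishes because the arc lies in $Z$. Thus the smoothing of $q$ is phantom.

If no adjacent smoothing is phantom, then $X'$ is smooth, and curve selection again gives (Sm). ∎

## 5. Unobstructed and toric germs

### Altmann's families

Let $Q$ be a lattice polygon with primitive edges, and let $V_Q$ be the toric variety of the cone over it. Let $Q=Q_0+\dots+Q_m$ be a lattice Minkowski decomposition. Let $\widetilde V$ be the toric variety of the cone generated by the sets $Q_i\times\{e_i\}$ in $\mathbb Z^2\oplus\mathbb Z^{m+1}$, and let $x_i$ be the character dual to $e_i$. For $z\in\mathbb C^{m+1}$ with $\sum z_i=0$, put
$$V_z=\{x_0+z_0=\dots=x_m+z_m\}\subset\widetilde V,$$
and write $x$ for the common value. This is a deformation of $V_Q$. Altmann [Al] proved that the reduced components of the semiuniversal deformation are exactly these families, for the decompositions that cannot be refined.

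Consider a point of $V_z$ where $x=\xi$, and let $I=\{i:z_i=\xi\}$. If $I$ is empty, the point is smooth. Otherwise, inverting the $x_j$ with $j\notin I$ splits off a torus with coordinates $x_j$, and the equations of $V_z$ eliminate these coordinates. What remains is a neighbourhood of the toric boundary in $V_{Q_I}$, where $Q_I=\sum_{i\in I}Q_i$. This has two consequences.

- **(A1)** All singular points of $V_z$ are toric.
- **(A2)** $V_z$ is smooth exactly when the $z_i$ are distinct and every $Q_i$ is a primitive segment or a unimodular triangle.

### Proof of Theorem B

By Theorem A, it suffices to prove (Per) $\Rightarrow$ (Top).

The singular points of nearby fibres are again unobstructed or toric, by openness of versality and (A1). By Proposition 2.3, no adjacent smoothing is phantom.

Assume (Per) and fix $p$. Let $R$ be the image of $H_3(L_p)$ in $H_3(M_p)$. Since $R$ is a quotient of $H_3(L_p)$, monodromy acts trivially on it, and $R^*\subset H^3(L_p)$. Extend $\Omega_{p,t}$ from the graph of the arc $\gamma_p$ to the family over $B_p\times\mathbb C$. Its period map restricts to
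$$m_p:S_p\times\mathbb C\to R^*.$$

We claim that $S_p$ is smooth and $m_p$ is a submersion. In the unobstructed case this follows from Lemma 2.2. In the toric case $b^{11}=0$, so $m_p(\cdot,0)$ is an embedding by the same lemma. Theorem C gives $\dim S_p\ge\dim R$, so this embedding is an isomorphism of germs.

Shrink $S_p\times\mathbb C$ to a product of balls on which $m_p$ is the first projection. The preimage of every linear subspace of $R^*$ is then a connected manifold.

Suppose that (Top) fails for an adjacent smoothing of a point $q$ over $y$, with $(y,0)$ in this neighbourhood. Let $R_q$ be the image of $H_3(M_q)$ in $H_3(M_p)$. By (4), every class in $R_q$ is the image of a class in $K$. In particular $R_q\subset R$. Consider the connected manifold
$$Z_q=\{m_p|_{R_q}=0\}.$$
By (Per), it contains the graph of $\gamma_p$. So its general fibre is smooth.

It also contains $(y,0)$. Indeed, the intersection form on $H_3(M_q)$ is zero, so every class of $H_3(M_q)$ comes from the link of $q$. By Lemma 2.1(4), the periods of these classes tend to zero as one approaches $(y,0)$ along the given adjacent smoothing.

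Now choose an arc in $Z_q$ through $(y,0)$ whose other fibres are smooth. Since $S_p$ is smooth, the complement of the discriminant near $y$ is connected. The Milnor fibre of $q$ along this arc therefore again has zero intersection form, and its third homology again has image $R_q$. Its periods vanish by the definition of $Z_q$. This is a phantom adjacent smoothing, a contradiction. ∎

## 6. The combinatorial criterion

### Proof of Corollary D

We make (Per) explicit. The torus $(\mathbb C^*)^2$ acts on each $V_z$ and preserves $x$. If $u_1,u_2$ are its coordinates, then
$$\Omega_z=dx\wedge d\log u_1\wedge d\log u_2$$
is a volume form on Altmann's family. Any other volume form is $f\Omega_z$ for a unit $f$.

The average of $f$ over the compact torus $T=(S^1)^2$ is a holomorphic unit depending only on $x$ and the parameters. Let $G$ be its primitive in $x$ that vanishes at $x=0$. For fixed small parameters, $G$ is injective near $x=0$.

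For an edge $e$ of $Q$, let $i(e)$ be the index of the summand that it comes from. The toric curve of $e$ in $V_Q$ is fixed by the circle in $T$ with direction $e$. Near a point of this curve other than the vertex, the fixed locus of that circle in $\widetilde V$ is the toric stratum of the corresponding edge of $Q_{i(e)}$. On this stratum $x_{i(e)}=0$. So on its intersection with $V_z$ we have $x=z_{i(e)}$.

Let $v$ be a vertex of $Q$ between consecutive edges $e^-$ and $e^+$. Choose a $T$-invariant link. The cycle $L\cap D_v$ is a family of $T$-orbits over an interval, with ends on the curves of $e^-$ and $e^+$. An equivariant trivialization of the boundaries carries it to an invariant cycle in $V_z$, with ends over $x=z_{i(e^-)}$ and $x=z_{i(e^+)}$. Integrating first over the orbits gives
$$\int_{L\cap D_v}f\,\Omega_z=\pm4\pi^2\big(G(z_{i(e^+)})-G(z_{i(e^-)})\big). \tag{6}$$
The sign depends only on the orientation of $Q$.

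Suppose that $X$ is smoothable. Then (Per) holds for some $S$. Fix a small $t\ne0$ and put $\zeta_i=\pm G(z_i(t))$ at each singular point, with the sign from (6). By (A2) and the injectivity of $G$, these numbers give a labelling. By (6), the period relation for the cycle cut by a Weil divisor is the equation in the corollary.

Conversely, suppose that such labellings are given. At each point, extend $\Omega$ to a volume form on Altmann's family. The map $z\mapsto(G(z_i))_i$, taken modulo the diagonal, has derivative $f(0)\cdot\mathrm{id}$ at the origin. So there is an arc $z(t)$ with
$$G(z_i(t))-G(z_j(t))=\pm\,t\,(\zeta_i-\zeta_j)\qquad\text{for all }i,j.$$
The $z_i(t)$ are distinct for $t\ne0$, so this arc is a smoothing by (A2). Since $K$ is spanned by the cycles of Weil divisors, (6) shows that these arcs satisfy (Per). Theorem B gives a smoothing of $X$. ∎

### Proof of Corollary E

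Let $F$ be a 2-face of $\Delta$ that is not a unimodular triangle, and let $\ell$ be the length of its dual edge. Over $F$, the hypersurface $X$ has $\ell$ singular points isomorphic to $V_F$. All singular points of $X$ arise in this way [W3, §2].

By the Grothendieck–Lefschetz theorem of Ravindra–Srinivas [RS], the class group of $X$ is generated by the toric divisors of the vertices $v$ of $\Delta$. At a point over $F$, the divisor of $v$ restricts to $D_v$ if $v\in F$. Otherwise it misses the point. Corollary D therefore gives one equation for each vertex of $\Delta$, namely that the jumps there sum to zero.

For part 1, fix one labelling $(\zeta_i)$ of each singular face $F$. Choose nonzero numbers $c_1,\dots,c_\ell$ with sum zero, which is possible because $\ell\ge2$. Use the labelling $(c_j\zeta_i)$ at the $j$-th point over $F$. The jumps then cancel face by face.

For part 2, the equations force every jump of the single labelling to vanish, so all its numbers coincide. But a labelling of a singular polygon has at least two summands, and these carry distinct numbers. ∎

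## References

- [Al] K. Altmann, *The versal deformation of an isolated toric Gorenstein singularity*, Invent. Math. 128 (1997).
- [AN] A. Andreotti, R. Narasimhan, *A topological property of Runge pairs*, Ann. of Math. 76 (1962).
- [El] R. Elkik, *Singularités rationnelles et déformations*, Invent. Math. 47 (1978).
- [F1] R. Friedman, *Simultaneous resolution of threefold double points*, Math. Ann. 274 (1986).
- [F2] R. Friedman, *Unobstructed deformations for singular Calabi–Yau varieties*, arXiv:2506.09857.
- [FL] R. Friedman, R. Laza, *Deformations of singular Fano and Calabi–Yau varieties*, arXiv:2203.04823.
- [Go] R. Goto, *Moduli spaces of topological calibrations, Calabi–Yau, hyperkähler, $G_2$ and Spin(7) structures*, Internat. J. Math. 15 (2004).
- [GL] G.-M. Greuel, E. Looijenga, *The dimension of smoothing components*, Duke Math. J. 52 (1985).
- [Gr] M. Gross, *Deforming Calabi–Yau threefolds*, Math. Ann. 308 (1997); revised version arXiv:alg-geom/9506022.
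- [Im] Y. Imagi, *Deformations of compact Calabi–Yau and Fano varieties with isolated singularities*, arXiv:2609.00758.
- [Ka] U. Karras, *Local cohomology along exceptional sets*, Math. Ann. 275 (1986).
- [Lo] E. Looijenga, *Riemann–Roch and smoothings of singularities*, Topology 25 (1986).
- [N1] Y. Namikawa, *Deformation theory of Calabi–Yau threefolds and certain invariants of singularities*, J. Algebraic Geom. 6 (1997).
- [N2] Y. Namikawa, *Stratified local moduli of Calabi–Yau threefolds*, Topology 41 (2002).
- [NS] Y. Namikawa, J. Steenbrink, *Global smoothing of Calabi–Yau threefolds*, Invent. Math. 122 (1995).
- [RS] G. V. Ravindra, V. Srinivas, *The Grothendieck–Lefschetz theorem for normal projective varieties*, J. Algebraic Geom. 15 (2006).
- [Sc] M. Schlessinger, *Rigidity of quotient singularities*, Invent. Math. 14 (1971).
- [St1] J. Steenbrink, *Mixed Hodge structures associated with isolated singularities*, Proc. Sympos. Pure Math. 40 (1983).
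- [St2] J. Steenbrink, *Vanishing theorems on singular spaces*, Astérisque 130 (1985).
- [Te] A. Tenie, *Global smoothing of singular Fano and Calabi–Yau varieties*, arXiv:2602.07615.
- [Wa] J. Wahl, *Smoothings of normal surface singularities*, Topology 20 (1981).
- [W1] B. J. Wuebben, *A vanishing-cycle obstruction to smoothing Calabi–Yau threefolds*, arXiv:2610.35911.
- [W2] B. J. Wuebben, *Smoothing Calabi–Yau threefolds with nodes and del Pezzo cone points*, arXiv:2610.35915.
- [W3] B. J. Wuebben, *Deformations of toric pairs and the smoothing of Batyrev Calabi–Yau threefolds*, arXiv:2610.06884.
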